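\documentclass[reqno,a4paper]{amsart}

\usepackage[a4paper,margin=1.25in]{geometry}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Prescribed critical regularity on every compact manifold]{Finitely generated groups with prescribed critical regularity on every compact manifold}
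\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $\alpha\in\{0\}\cup[1,\infty]$ we construct a finitely generated group which, for every compact manifold $M$ of positive dimension, embeds into $\Diff^\beta(M)$ exactly when $\beta\le\alpha$. For each $\alpha\in(1,\infty]$ we construct a second one, which embeds exactly when $\beta<\alpha$. The groups do not depend on $M$. In particular, there is a finitely generated group with a faithful $C^k$-action on the interval for every finite $k$, and with no faithful $C^\infty$-action on any compact manifold.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Throughout, manifolds are smooth, nonempty and of positive dimension. They may have boundary and need not be connected. For a compact manifold $M$ and $\alpha\in\cR:=\{0\}\cup[1,\infty]$, let $\Diff^\alpha(M)$ be the group of $C^\alpha$-diffeomorphisms of $M$. A non-integer exponent is understood in the H\"older sense, and $\Diff^0(M)$ is the homeomorphism group. These groups shrink as $\alpha$ grows, and we ask how much of this is visible in their finitely generated subgroups. The set of $\beta$ for which a given group $G$ embeds into $\Diff^\beta(M)$ is an initial segment of $\cR$. If this segment has a largest element, that element is called the \emph{critical regularity} of $G$ on $M$, and is denoted by $\Crit_M(G)$.

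By a theorem of Filipkiewicz~\cite{Fil}, diffeomorphism groups of different integer regularities are never isomorphic. The question for finitely generated subgroups was first studied in dimension one. On the circle and the interval, Kim and Koberda~\cite{KK} realized every $\alpha\in[1,\infty)$ as the critical regularity of a finitely generated group. They also obtained groups that embed in every regularity below a given finite $\alpha$, but not in regularity $\alpha$. Mann and Wolff~\cite{MW} found another route to groups of critical regularity, through differentiable rigidity, and proposed it as an approach in higher dimensions. Escayola and Nyberg-Brodda~\cite{ENB} recently proved that, for $n\ge2$ and $1\le\alpha<\infty$, each of the manifolds $\mathbb S^n$ and $\R\mathbb P^n$ carries a finitely generated group of critical regularity $\alpha$. Their groups depend on the manifold. The restriction to spheres and projective spaces comes from their use of the rigidity theorem of Brown, Rodriguez Hertz, and Wang~\cite{BRHW} for actions of $\SL_{n+1}(\Z)$, and they leave the case of other manifolds open.

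We settle the problem for all compact manifolds and all exponents, with groups that do not depend on the manifold or on its dimension.

\begin{thm}\label{thm:main}
There are finitely generated groups $G_\alpha$, for $\alpha\in\cR$, and $G^-_\alpha$, for $\alpha\in(1,\infty]$, such that the following hold for every compact manifold $M$ and every $\beta\in\cR$.
\begin{enumerate}
\item $G_\alpha$ embeds into $\Diff^\beta(M)$ if and only if $\beta\le\alpha$. Thus $\Crit_M(G_\alpha)=\alpha$.
\item $G^-_\alpha$ embeds into $\Diff^\beta(M)$ if and only if $\beta<\alpha$.
\end{enumerate}
Moreover, $G_0$ is finitely presented.
\end{thm}

Hence every nonempty initial segment of $\cR$ occurs, on all compact manifolds at once. As far as we know, the existence of $G_\infty^-$ is new even for the interval and the circle. It also follows that, for compact manifolds $M$ and $N$ of any dimensions, the abstract group $\Diff^\alpha(M)$ can embed into $\Diff^\beta(N)$ only if $\beta\le\alpha$. Compactness is needed in Theorem~\ref{thm:main}, since every finitely generated group is the deck group of a covering of a closed surface. We do not treat the finer moduli of continuity considered in dimension one in \cite{KK,MW}.

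In place of lattice rigidity we use the following theorem. Let $F$ be Thompson's group, acting on $X:=\Z[1/2]$ as recalled in Section~\ref{ss:F}. For a group $L$, let $L\wr_XF=\bigl(\bigoplus_{q\in X}L_q\bigr)\rtimes F$ be the permutational wreath product, where each $L_q$ is a copy of $L$.

\begin{thm}\label{thm:mult}
Let $L$ be any group, and let $L\wr_XF$ act on a compact manifold $M$ by $C^1$-diffeomorphisms. Then there is $m\ge1$ such that each point of $M$ is fixed by $[L_q,L_q]$ for all but at most $m$ values of $q\in X$.
\end{thm}

\subsection{Outline of the construction}
All our groups act on an interval, and hence on a ball in any manifold. The work lies in excluding smoother actions on a manifold $M$ of arbitrary dimension $d$. As in \cite{KK}, the obstruction is that a very regular diffeomorphism with many fixed points cannot move points far.

Consider $2^\ell$ small diffeomorphisms of the line with disjoint supports. By Theorem~\ref{thm:mult}, their supports in $M$ overlap with bounded multiplicity. So one of them, say $g$, has a $\delta$-dense set of fixed points with $\delta\approx2^{-\ell/d}$. We adjoin a generator that makes certain products of these diffeomorphisms very short. This allows us to conclude that, in a $C^\beta$-action, $g$ moves points of $M$ by roughly $\delta^\beta$ at most. The shortening device comes from the study of distortion \cite{CF,Avila}, and Hurtado~\cite{Hur} used distortion in a similar spirit to control homomorphisms of full diffeomorphism groups.

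If $g$ displaces the support of a much smaller diffeomorphism $g'$, then Theorem~\ref{thm:mult} shows that the fixed points of $g'$ are roughly $\delta^\beta$-dense, and we can iterate. Each step raises the scale in $M$ to the power $\beta$, whereas $C^\alpha$-regularity only requires raising the scale on the line to the power $\alpha$. For $\beta>\alpha$ this contradicts the Lipschitz continuity of the generators.

To prove Theorem~\ref{thm:mult}, we run a random walk on many commuting copies of $F$. An entropy estimate shows that its derivatives grow at an arbitrarily small exponential rate. The pigeonhole principle then gives elements that almost fix prescribed points, and a commutator identity turns almost fixed points into fixed points.

\section{Preliminaries}

\noindent This section contains the facts about the line, Thompson's group and smooth functions that we need. We write $[g,h]=ghg^{-1}h^{-1}$, and we say that a map is \emph{supported} in $U$ if it is the identity outside $U$. For $1\le\beta<\infty$, the $C^\beta$-norm is $\|\cdot\|_\beta$. Compact manifolds carry a fixed Riemannian metric, and $\dist$ is the minimum of $1$ and the Riemannian distance, with $\dist(x,\varnothing)=1$. The letter $C$ denotes positive constants that may change from line to line.

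\subsection{Diffeomorphisms of the line}
For $\beta\in\cR$, let $\A^\beta$ be the group of increasing $C^\beta$-diffeomorphisms of $\R$ that are affine near $+\infty$ and affine near $-\infty$. Put $J=[-1/4,1/4]$. Fix an odd $C^\infty$-diffeomorphism $\psi$ from $\R$ onto the interior of $J$, equal to the identity on $[-1/8,1/8]$, with $\psi(x)=1/4-1/\log\log x$ for large $x$. For an increasing homeomorphism $g$ of $\R$, let $\bar g$ be $\psi g\psi^{-1}$, extended by the identity. This is the flattening trick of Muller and Tsuboi (see \cite{Tsuboi}).

\begin{lemma}\label{lem:flat}
Let $\beta\in\cR$. The map $g\mapsto\bar g$ is an injective homomorphism $\A^\beta\to\A^\beta$. Moreover, $\A^\beta$ embeds into $\Diff^\beta(M)$ for every compact manifold $M$.
\end{lemma}
\begin{proof}
In the coordinate $u=1/\log\log x$ near the right endpoint of $J$, we have
\[
x\partial_x=-u^2e^{-1/u}\partial_u,\qquad \partial_x=-u^2e^{-1/u}\exp(-e^{1/u})\,\partial_u .
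\]
Both fields are flat at $u=0$, and the left endpoint is symmetric. Hence $\bar g$ is smooth when $g$ is affine, which gives the first assertion. For the second, let $g$ act on the unit ball of a chart of $M$ by $x\mapsto\bigl(\tfrac12+\bar g(|x|-\tfrac12)\bigr)x/|x|$, and by the identity elsewhere.
\end{proof}

Let $\tau_t$ and $a_\lambda$ be the images of $x\mapsto x+t$ and $x\mapsto\lambda x$ under $g\mapsto\bar g$. Then $a_\lambda\tau_ta_\lambda^{-1}=\tau_{\lambda t}$, and $\tau_t(x)=x+t$ whenever $x$ and $x+t$ lie in $[-1/8,1/8]$. As $\tau_t$ is a smooth flow supported in $J$, we have
\begin{equation}\label{eq:tau}
\|\tau_t-\id\|_\beta\le C_\beta|t|\qquad(|t|\le1).
\end{equation}

\begin{lemma}\label{lem:conj}
Let $\Sigma\subset\A^\infty$ be finite and let $1\le\beta<\infty$. There is $C\ge1$ with the following property. If $w$ is a product of $n$ elements of $\Sigma$, and $g\in\A^\infty$ is compactly supported with $C^n\|g-\id\|_\beta\le1$, then $\|wgw^{-1}-\id\|_\beta\le C^n\|g-\id\|_\beta$.
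\end{lemma}
\begin{proof}
For $s\in\Sigma$ we have
\[
sgs^{-1}-\id=\Bigl((g-\id)\int_0^1s'\circ\bigl(\id+t(g-\id)\bigr)\,dt\Bigr)\circ s^{-1}.
\]
All derivatives of $s$ and $s^{-1}$ are bounded, so the integral is bounded in $C^\beta$ when $\|g-\id\|_\beta\le1$. This proves the case $n=1$, and induction does the rest.
\end{proof}

\subsection{Thompson's group and its wreath products}\label{ss:F}
Let $F$ be the group of homeomorphisms of $\R$ that are piecewise of the form $x\mapsto2^nx+q$, with $n\in\Z$, $q\in X$ and finitely many breakpoints, all in $X$, and that are integer translations near each end. Let $F_{[0,1]}$ be the subgroup supported in $[0,1]$. The following facts are standard \cite{BB,CFP}. The groups $F$ and $F_{[0,1]}$ are isomorphic, finitely presented and two-generated. The commutator subgroup of $F_{[0,1]}$ consists of the elements compactly supported in $(0,1)$. For every $k$, the group $F$ is transitive on increasing $k$-tuples in $X$, and its point stabilizers in $X$ are isomorphic to $F\times F$.

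Put $T(x)=x+1$. Choose $\sigma_0,\sigma_1\in F$ with $\sigma_0(x)=x/2$ and $\sigma_1(x)=(x+1)/2$ on $[0,1]$. For $0\le i<2^\ell$, there is a product $\sigma_{\ell,i}$ of $\ell$ of these two elements with
\[
\sigma_{\ell,i}(x)=2^{-\ell}(x+i)\qquad(x\in[0,1]).
\]
The next lemma is an instance of a construction of Ghys and Sergiescu~\cite{GS}.

\begin{lemma}\label{lem:GS}
There are a homomorphism $\theta\colon F\to\A^\infty$ with $\theta(T)=T$, and increasing $C^\infty$-diffeomorphisms $\iota_q$ of $\R$ for $q\in X$, such that:
\begin{enumerate}
\item $\iota_q=T^q$ for $q\in\Z$, and the intervals $J_q:=\iota_q(J)$ are pairwise disjoint and ordered like their indices;
\item $\theta(g)\circ\iota_q=\iota_{g(q)}$ on $J$, for all $g\in F$ and $q\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a $C^\infty$-diffeomorphism $\phi$ of $\R$ with $\phi=\id$ on $J$ and $\phi(x+1)=\phi(x)+2$. The group of affine maps $x\mapsto2^nx+q$ has the presentation $\langle D,T\mid DTD^{-1}=T^2\rangle$, where $D(x)=2x$. So $D\mapsto\phi$, $T\mapsto T$ defines an action $\theta_0$ of this group. Let $\iota_q=\theta_0(x\mapsto x+q)$. If $g$ is such an affine map, with slope $2^n$, then $\theta_0(g)\iota_q=\iota_{g(q)}\phi^n$, which equals $\iota_{g(q)}$ on $J$. In particular, $\phi^n(J_q)=J+2^nq$ for large $n$. This proves (1).

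Let $g\in F$ have breakpoints among $q_1<\dots<q_r$, and affine pieces $g_0,\dots,g_r$. The maps $\theta_0(g_{j-1})$ and $\theta_0(g_j)$ agree on $J_{q_j}$. Switching from the first to the second on $J_{q_j}$, for each $j$, we obtain an element $\theta(g)\in\A^\infty$ satisfying (2). Adding points to the list $q_1,\dots,q_r$ does not change $\theta(g)$, so $\theta$ is a homomorphism.
\end{proof}

Suppose that $L$ is a group of homeomorphisms of $\R$ supported in $J$. By Lemma~\ref{lem:GS}, the unrestricted wreath product $L^X\rtimes F$ acts faithfully on $\R$ by homeomorphisms: $F$ acts through $\theta$, and $f\in L^X$ acts by $\iota_qf(q)\iota_q^{-1}$ on each $J_q$ and trivially elsewhere. We call this the \emph{standard action}. If $L\le\A^\beta$, it embeds $L\wr_XF$ into $\A^\beta$.

\subsection{Functions with many zeros}
The point of the next lemma is that only a bounded number of zeros is used.

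\begin{lemma}\label{lem:zeros}
Let $M$ be a compact manifold and $1\le\beta<\infty$. There are $N,C\ge1$ with the following property. Let $E\subset M$ be closed, put $\delta=\sup_y\dist(y,E)$, and let $x\in M$. Then there is a set $E_x\subset E$ of at most $N$ points such that
\[
|u(x)|\le C\|u\|_\beta\,\delta^\beta\qquad\text{for every $u\in C^\beta(M)$ vanishing on $E_x$.}
\]
\end{lemma}
\begin{proof}
We may assume that $\delta$ is positive and small. Let $d=\dim M$. We work in one of finitely many charts, with values in $\{y\in\R^d:y_d\ge0\}$, that contains a neighbourhood of $x$ of definite size. Put $r=\lceil\beta\rceil-1$ and $Q=\{1,\dots,r+1\}^d$. A polynomial $P$ of degree at most $r$ is determined by its values on $Q$. Hence there is $\eps>0$ such that $|P(0)|\le C\max_{a\in Q}|P(y_a)|$ whenever $|y_a-a|\le\eps$ for all $a\in Q$. If $\lambda$ is a large constant multiple of $\delta$, we can choose such points $y_a$ with $x+\lambda y_a\in E$. Let $E_x=\{x+\lambda y_a:a\in Q\}$. If $u$ vanishes on $E_x$, then the Taylor polynomial $P$ of degree $r$ of $y\mapsto u(x+\lambda y)$ at $0$ satisfies $|P(y_a)|\le C\|u\|_\beta\lambda^\beta$. As $P(0)=u(x)$, the lemma follows.
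\end{proof}

\subsection{Higman's group and Thurston stability}
The following two results are used only for the group $G_0$.

\begin{theorem}[Higman \cite{Hig51}; Rivas and Triestino \cite{RT}]\label{thm:higman}
There is an infinite finitely presented group $H$ that has no nontrivial finite quotient and acts faithfully on $\R$ by increasing homeomorphisms.
\end{theorem}

\begin{theorem}[Thurston \cite{Thu}]\label{thm:thurston}
Let a finitely generated perfect group act by $C^1$-diffeomorphisms on a connected manifold without boundary. If it fixes a point and acts trivially on the tangent space there, then the action is trivial.
\end{theorem}

\section{Constructing the groups}\label{sec:groups}

\noindent We define the groups and embed each of them into the appropriate groups $\A^\beta$. By Lemma~\ref{lem:flat}, this proves the existence of all the embeddings in Theorem~\ref{thm:main}.

\subsection{A general construction}\label{ss:general}
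Let $\Gamma$ be a finitely generated group containing $F$, and let $\ell\ge1$. A \emph{row of level $\ell$} is a family $(g_i)_{i\in\Z}$ of commuting elements of $\Gamma$ such that $Tg_iT^{-1}=g_{i+2^\ell}$. For a finite set $A\subset\Z$ we write $g_A=\prod_{i\in A}g_i$. A \emph{cube of level $\ell$} is a subset of $\{0,\dots,2^\ell-1\}$ obtained by prescribing at most $\sqrt\ell$ of the $\ell$ binary digits.

Let $\cS$ be a collection of rows, with at least one and at most $\ell$ rows of each level $\ell$. Form all the products $g_A$, where $(g_i)$ is a row in $\cS$ and $A$ is a cube of the same level, and list them by nondecreasing level as $f_1,f_2,\dots$. If $f_n$ has level $\ell$, then $n\le\ell^2(2\ell+1)^{\sqrt\ell}$, so
\begin{equation}\label{eq:count}
1+\log_2n\le C\ell^{2/3}.
\end{equation}
List $X\cap(0,1)$ by nondecreasing denominator as $q_1,q_2,\dots$. Then $q_n=w_n(0)$, where $w_n$ is a product of at most $1+\log_2n$ of the elements $\sigma_0,\sigma_1$. Let $f\in\Gamma^X$ take the value $f_n$ at $q_n$ and be trivial elsewhere, and set
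\[
G(\Gamma,\cS):=\langle\,\Gamma\wr_XF,\ f\,\rangle\le\Gamma^X\rtimes F.
\]
This group is finitely generated, and we denote a word length on it by $|\cdot|$. We identify $\Gamma$ with its copy at $0\in X$. The elements $w_n$ are taken in the outer copy of $F$, while $T$ is taken in $\Gamma$.

\begin{lemma}\label{lem:short}
If $(g_i)\in\cS$ and the cube $A$ have level $\ell$, and $r\ge1$, then
\[
\bigl|g_A\,g_{A+r2^\ell}^{-1}\bigr|\le C(\ell^{2/3}+r).
\]
\end{lemma}
\begin{proof}
Write $g_A=f_n$. The element $w_n^{-1}fw_n\in\Gamma^X$ takes the value $f_n$ at $0$. Therefore $[w_n^{-1}fw_n,T^r]=[g_A,T^r]=g_Ag_{A+r2^\ell}^{-1}$, and \eqref{eq:count} applies.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $1\le\beta<\infty$. Suppose that $\Gamma$ can be embedded into $\A^\infty$ so that every $f_n$ is supported in $[-1,2]$ and satisfies $\|f_n-\id\|_\beta\le C2^{-\ell^{3/4}}$, where $\ell$ is its level. Then $G(\Gamma,\cS)$ embeds into $\A^\beta$.
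\end{lemma}
\begin{proof}
Use the standard action of $\bar\Gamma^X\rtimes F$. The subgroup $\bar\Gamma\wr_XF$ lies in $\A^\infty$. The element $f$ acts as $\id+\sum_n(u_n-\id)$, where $u_n=\theta(w_n)\bar f_n\theta(w_n)^{-1}$ is supported in $J_{q_n}$. On $[-1,2]$ the map $\psi$ agrees with an element of $\A^\infty$. So Lemma~\ref{lem:conj} and \eqref{eq:count} give, for large $n$,
\[
\|u_n-\id\|_\beta\le\exp(C\ell^{2/3})\,2^{-\ell^{3/4}}\le n^{-2}.
\]
Thus $f$ acts by a compactly supported $C^\beta$-homeomorphism. Its derivative is positive, because at each point at most one of the terms $u_n'-1$ is nonzero.
\end{proof}

\subsection{Groups for finite exponents}\label{ss:finite}
Let $L=\langle\tau_1,a_2\rangle$. For $t\in X$ we have $\tau_t=[a_2,\tau_t]\in[L,L]$. Let $\Gamma\le\A^\infty$ be generated by $L\wr_XF$, in its standard action, and the map $x\mapsto2x$. Since $T\in\Gamma$, this group contains the affine maps $b_{p,n}(x)=p+2^{-n}x$, for $p\in X$ and $n\ge0$. For $t\in X$, put
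\[
\tau(p,n,t)=b_{p,n}\tau_tb_{p,n}^{-1}\in\Gamma.
\]
This map is supported in $p+2^{-n}J$, and
\begin{equation}\label{eq:translates}
\tau(p+r2^{-n},n,t)\in b_{p,n}[L_r,L_r]b_{p,n}^{-1}\qquad(r\in\Z).
\end{equation}

Let $(\alpha_\ell)_{\ell\ge1}$ be real numbers with $\alpha_\ell\ge1+\ell^{-1/4}$. For each $\ell$, define integers $n_j=n_j(\ell)$ by $n_0=\ell$ and $n_{j+1}=\lceil\alpha_\ell n_j\rceil$. By induction,
\begin{equation}\label{eq:nj}
n_{j+1}-n_j\ge\ell^{3/4},\qquad n_j\le(\ell+j)\,\alpha_\ell^{\,j}.
\end{equation}
For $0\le j<\ell$, the disjointly supported elements
\[
g_i^{(j)}=\tau\bigl(i2^{-\ell},\,n_j,\,2^{n_j-n_{j+1}}\bigr)\qquad(i\in\Z)
\]
form a row of level $\ell$. Let $\cS$ consist of all these rows. We define
\begin{align*}
G_\alpha&=G(\Gamma,\cS)\quad\text{with }\alpha_\ell=\alpha+\ell^{-1/4}, &&1\le\alpha<\infty,\\
G^-_\alpha&=G(\Gamma,\cS)\quad\text{with }\alpha_\ell=\max\{\alpha-\ell^{-1/4},\,1+\ell^{-1/4}\}, &&1<\alpha<\infty.
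\end{align*}

\begin{lemma}
The group $G_\alpha$ embeds into $\A^\alpha$, and $G_\alpha^-$ embeds into $\A^\beta$ for $1\le\beta<\alpha$.
\end{lemma}
\begin{proof}
Put $\beta=\alpha$ in the first case. In both cases $\alpha_\ell\ge\beta+\ell^{-1/4}$ for large $\ell$. By \eqref{eq:tau} and rescaling,
\[
\|g_i^{(j)}-\id\|_\beta\le C2^{(\beta-1)n_j}2^{n_j-n_{j+1}}\le C2^{-(\alpha_\ell-\beta)n_j}\le C2^{-\ell^{3/4}}.
\]
The $C^\beta$-norm of a finite sum of functions with disjoint supports is at most a constant times the largest of their norms. So the same bound holds for $g_A^{(j)}$, and Lemma~\ref{lem:regular} applies.
\end{proof}

\subsection{Groups for the infinite exponent}\label{ss:infinite}
We take $G_\infty=\Z$. For $G_\infty^-$, let $L=\Z\wr\Z$, with $a$ generating the acting group and $\tau$ generating one factor of the base. Let $\Gamma=L\wr_XF$. For each $\ell$ we take one row of level $\ell$, in which $g_i$ is the copy of $a^\ell[a,\tau]a^{-\ell}$ in $L_{i2^{-\ell}}$. Let $\cS$ consist of these rows, and put $G^-_\infty=G(\Gamma,\cS)$.

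\begin{lemma}
The group $G_\infty^-$ embeds into $\A^\beta$ for every $1\le\beta<\infty$.
\end{lemma}
\begin{proof}
For any transcendental $\lambda\in(0,1)$, the assignment $a\mapsto a_\lambda$, $\tau\mapsto\tau_1$ is injective on $L$. The standard action then embeds $\Gamma$ into $\A^\infty$. For $0\le i<2^\ell$, the element $g_i$ becomes the conjugate of $\tau_{\lambda^\ell(\lambda-1)}$ by $\theta(\sigma_{\ell,i})$, and is supported in $[-1,2]$. By \eqref{eq:tau} and Lemma~\ref{lem:conj}, for small $\lambda$ every cube $A$ of level $\ell$ satisfies $\|g_A-\id\|_\beta\le(C\lambda)^\ell$, where $C$ depends on $\beta$ but not on $\lambda$. Choose $\lambda$ with $C\lambda\le1/2$ and apply Lemma~\ref{lem:regular}.
\end{proof}

\subsection{The group for the exponent zero}
Let $G_0=H\wr_XF$, where $H$ is the group in Theorem~\ref{thm:higman}. The standard action of $\bar H\wr_XF$ embeds $G_0$ into $\A^0$. By a theorem of Cornulier~\cite[Theorem~1.1]{Cor}, a permutational wreath product of finitely presented groups is finitely presented if the point stabilizers are finitely generated and there are finitely many orbits of pairs. Hence $G_0$ is finitely presented.

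\section{Proof of Theorem \ref{thm:main}}

\noindent It remains to rule out embeddings of higher regularity. We use Theorem~\ref{thm:mult}, which is proved in Section~\ref{sec:mult}. Fix a compact manifold $M$ of dimension $d$. For a homeomorphism $g$ of $M$, put
\[
\Delta(g)=\sup_{x\in M}\dist(x,gx),\qquad\delta(g)=\sup_{x\in M}\dist(x,\Fix g).
\]
If a finitely generated group acts on $M$ by $C^1$-diffeomorphisms, then its generators are bi-Lipschitz, and so
\begin{equation}\label{eq:lower}
\Delta(hgh^{-1})\ge\exp(-C|h|)\,\Delta(g).
\end{equation}
The next proposition bounds $\Delta$ from above.

\begin{proposition}\label{prop:upper}
Let $G(\Gamma,\cS)$ act on $M$ by $C^\beta$-diffeomorphisms, where $1\le\beta<\infty$. Suppose that there is $m\ge1$ such that, for every row $(g_i)\in\cS$ and every $x\in M$, at most $m$ indices $i\in\Z$ satisfy $g_ix\ne x$. Then there is $C$ such that, for every row $(g_i)\in\cS$ of sufficiently large level $\ell$,
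\begin{enumerate}
\item $\delta(g_i)\le C2^{-\ell/d}$ for some $0\le i<2^\ell$;
\item $\Delta(g_i)\le\exp(C\ell^{2/3})\,\delta(g_i)^\beta$ for all $0\le i<2^\ell$.
\end{enumerate}
\end{proposition}
\begin{proof}
There is a $C2^{-\ell/d}$-dense subset of $M$ with fewer than $2^\ell/m$ points. By hypothesis, some $g_i$ with $0\le i<2^\ell$ fixes all of them. This proves (1).

For (2), fix $i$ and $x\in M$. Apply Lemma~\ref{lem:zeros} to $E=\Fix g_i$ to obtain $E_x$. Let $B$ be the set of integers $j\ne i$ such that $g_j$ moves some point of $E_x\cup\{x\}$. Then $\#B\le m':=m(N+1)$. Suppose that $\sqrt\ell\ge m'$. For each $j\in B$ with $0\le j<2^\ell$, choose a binary digit at which $j$ differs from $i$. Requiring these digits to be those of $i$ gives a cube $A$ that contains $i$ and misses $B$. There is also $1\le r\le m'+1$ such that $A+r2^\ell$ misses $B$. The element
\[
h=g_A\,g_{A+r2^\ell}^{-1}
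\]
then agrees with $g_i$ on $E_x\cup\{x\}$, and $|h|\le C\ell^{2/3}$ by Lemma~\ref{lem:short}.

Fix a smooth embedding $\Phi$ of $M$ into a Euclidean space. Composition with a $C^\beta$-diffeomorphism is a bounded linear operator on $C^\beta(M)$. Applying this to the generators, we see that $u=\Phi\circ h-\Phi$ satisfies $\|u\|_\beta\le\exp(C\ell^{2/3})$. Since $u$ vanishes on $E_x$, Lemma~\ref{lem:zeros} gives
\[
\dist(x,g_ix)=\dist(x,hx)\le C|u(x)|\le\exp(C\ell^{2/3})\,\delta(g_i)^\beta.\qedhere
\]
\end{proof}

\subsection{The case of finite exponents}
We must show that $G_\alpha$ does not embed into $\Diff^\beta(M)$ for $\alpha<\beta<\infty$, and that $G_\alpha^-$ does not embed for $\beta=\alpha$. In both cases $\beta>1$, and
\begin{equation}\label{eq:gap}
\alpha_\ell\le\beta-\ell^{-1/4}\qquad\text{for large }\ell.
\end{equation}
Suppose that there is such an embedding. Let $m$ be given by Theorem~\ref{thm:mult} for the subgroup $L\wr_XF\le\Gamma$. By \eqref{eq:translates}, for all $p,n,t$,
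\begin{equation}\label{eq:mult}
\text{each $x\in M$ is moved by $\tau(p+r2^{-n},n,t)$ for at most $m$ integers $r$.}
\end{equation}
In particular, Proposition~\ref{prop:upper} applies. Let $\ell$ be large, and choose $0\le i<2^\ell$ with $\delta(g_i^{(0)})\le C2^{-\ell/d}$. Write $p=i2^{-\ell}$ and $\gamma_j=g_i^{(j)}$.

We claim that
\begin{equation}\label{eq:step}
\delta(\gamma_{j+1})\le m\,\Delta(\gamma_j)\qquad(0\le j<\ell-1).
\end{equation}
By \eqref{eq:nj} we may assume that $(m+1)2^{n_j-n_{j+1}}\le1/8$. Then, for $0\le r\le m$, the map $\gamma_j^r$ of the line is the translation by $r2^{-n_{j+1}}$ on the interval $p+2^{-n_{j+1}}J$, which supports $\gamma_{j+1}$. Hence
\[
\gamma_j^r\gamma_{j+1}\gamma_j^{-r}=\tau\bigl(p+r2^{-n_{j+1}},\,n_{j+1},\,2^{n_{j+1}-n_{j+2}}\bigr).
\]
By \eqref{eq:mult}, every $x\in M$ is fixed by one of these $m+1$ elements. For that value of $r$, the point $\gamma_j^{-r}x$ lies in $\Fix\gamma_{j+1}$ and is within $m\Delta(\gamma_j)$ of $x$. This proves \eqref{eq:step}.

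Put $u_j=-\log\delta(\gamma_j)$ for $0\le j<\ell$, and $u_\ell=-\log\Delta(\gamma_{\ell-1})$. By Proposition~\ref{prop:upper}(2) and \eqref{eq:step}, we have $u_{j+1}\ge\beta u_j-C\ell^{2/3}$ for $0\le j<\ell$. Since $u_0\ge(\ell/d)\log2-C$, it follows that, for large $\ell$,
\[
u_\ell\ge\beta^\ell\Bigl(u_0-\frac{C\ell^{2/3}}{\beta-1}\Bigr)\ge\frac{\ell\beta^\ell}{2d}.
\]
On the other hand, $\gamma_j$ is the conjugate of $\tau_1$ by $b_{p,n_j}a_2^{n_j-n_{j+1}}$. This conjugator has length at most $Cn_{j+1}$, because $b_{p,n_j}$ is a product of $n_j$ maps of the form $x\mapsto x/2$ or $x\mapsto(x+1)/2$. The action is faithful, so $\Delta(\tau_1)>0$. Thus \eqref{eq:lower} and \eqref{eq:nj} give $u_\ell\le Cn_\ell\le C\ell\alpha_\ell^{\,\ell}$. Therefore $(\alpha_\ell/\beta)^\ell$ is bounded away from zero. But $(\alpha_\ell/\beta)^\ell\le\exp(-\ell^{3/4}/\beta)$ by \eqref{eq:gap}, a contradiction.

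\subsection{The case of the infinite exponent}
Suppose that $G^-_\infty$ embeds into $\Diff^\infty(M)$. In the row of level $\ell$, each $g_i$ with $0\le i<2^\ell$ is conjugate to the nontrivial element $[a,\tau]\in L_0$ by an element of length at most $C\ell$. By \eqref{eq:lower}, there is $K$ such that $\Delta(g_i)\ge\exp(-K\ell)$ for all such $\ell$ and $i$.

By Theorem~\ref{thm:mult}, applied to $\Gamma=L\wr_XF$, we may use Proposition~\ref{prop:upper} with any finite $\beta\ge1$. For large $\ell$ it gives
\[
\exp(-K\ell)\le\exp(C_\beta\ell^{2/3})\,2^{-\beta\ell/d}.
\]
Letting $\ell\to\infty$ yields $\beta\log2\le Kd$. This is absurd, since $K$ does not depend on $\beta$.

\subsection{The case of the exponent zero}
Let $G_0=H\wr_XF$ act on $M$ by $C^1$-diffeomorphisms. Choose an interior point in each component of $M$. The group $H$ is finitely generated and has no nontrivial finite quotient, so it is perfect. By Theorem~\ref{thm:mult}, some copy $H_q$ fixes all the chosen points. Finitely generated linear groups are residually finite, by Malcev's theorem, so $H_q$ acts trivially on the tangent spaces at these points. Theorem~\ref{thm:thurston}, applied to the interior of each component, shows that $H_q$ acts trivially on $M$. Hence the action is not faithful. This completes the proof of Theorem~\ref{thm:main}.\qed

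\section{Proof of Theorem \ref{thm:mult}}\label{sec:mult}

\noindent Let $L\wr_XF$ act by $C^1$-diffeomorphisms on a compact manifold $M$ of dimension $d$. For $g\in F$ and $x\in M$, put
\[
\|g\|_x=\max\{\|D_xg\|,\|(D_xg)^{-1}\|\}\ge1.
\]
We first construct a random walk on $F$ along which this quantity grows slowly.

\subsection{Commuting random walks}

\begin{lemma}\label{lem:S}
There are a set $S\subset F_{[0,1]}$ of eight elements and a nonempty open interval $U\subset(0,1)$ such that:
\begin{enumerate}
\item the intervals $w(U)$ are pairwise disjoint, as $w$ ranges over the positive words in $S$, including the empty word;
\item the identity is represented by a word in $S^{\pm1}$ in which every element of $S$ has exponent sum $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma$ consist of two generators of $F_{[0,1]}$ and their inverses. Choose points $p_g\in(0,1)$, for $g\in\Sigma$, so that the eight points $p_g,g(p_g)$ are distinct. Let $V\subset(0,1)$ be a compact interval containing them in its interior. Choose $c_g\in[F_{[0,1]},F_{[0,1]}]$ sending $V$ so close to $p_g$ that the eight intervals $c_g(V),gc_g(V)$ are disjoint and contained in $V$. Let $S=\{c_g,gc_g:g\in\Sigma\}$, and let $U\subset V$ avoid these eight intervals. Then (1) holds by ping-pong. The set $S$ generates $F_{[0,1]}$, and the product of its elements lies in the commutator subgroup. This gives (2).
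\end{proof}

Let $k=2^\ell\ge2$. For $0\le i<k$, put $S_i=\sigma_{\ell,i}S\sigma_{\ell,i}^{-1}$ and $U_i=\sigma_{\ell,i}(U)$. The elements of $S_i$ are supported in $V_i:=[i/k,(i+1)/k]$, so they commute with those of $S_j$ for $j\ne i$. Their word lengths in $F$ are at most $C\log k$, and hence
\begin{equation}\label{eq:kappa}
\kappa:=\max\{\log\|s\|_x: s\in S_0\cup\dots\cup S_{k-1},\ x\in M\}\le C\log k,
\end{equation}
with $C$ independent of $k$. Let $\mu_i$ be the uniform probability measure on $S_i$, and let $\mu=\frac1k\sum_i\mu_i$. We write $h_r$ for a product of $r$ independent random elements with law $\mu$.

Call $\gamma\in F$ \emph{displacing} if it preserves each $V_i$ and there is a nonempty set $A(\gamma)\subset\{0,\dots,k-1\}$ such that $\gamma(U_i)\cap U_i=\varnothing$ for $i\in A(\gamma)$, and $\gamma=\id$ on $V_i$ for $i\notin A(\gamma)$. By Lemma~\ref{lem:S}(1), if $h\ne h'$ are two values of $h_r$, then $h'^{-1}h$ is displacing. Also, once the index $i$ used at each step is known, the value of $h_r$ determines all the steps. Therefore
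\begin{equation}\label{eq:spread}
\text{every value of $h_r$ has probability at most $8^{-r}$.}
\end{equation}

\subsection{An entropy bound}
An element $g$ acts on $TM\oplus T^*M$ by $(v,\xi)\mapsto(D_xg\,v,\ \xi\circ(D_xg)^{-1})$. On the fibre over $x$, this linear map and its inverse both have norm $\|g\|_x$. Let $Z$ be the unit sphere bundle of $TM\oplus T^*M$, with the induced action. For $z\in Z$, let $c(g,z)$ be the logarithm of the length of the image of $z$ under the linear map. Then $c(g,\cdot)$ is continuous, $|c(g,z)|\le\log\|g\|_x$ for $z$ over $x$, and
\[
c(gh,z)=c(g,hz)+c(h,z).
\]

The next lemma is a version, for commuting walks and $C^1$-actions, of the bound of Furstenberg entropy by dimension times exponent. That bound goes back to Ledrappier~\cite{Led}; see also \cite{BRH}. We write $\I(\cdot\,;\cdot)$ for mutual information. We use its chain rule, the data processing inequality, its lower semicontinuity under weak convergence of the joint law, and Pinsker's inequality $\|\nu'-\nu\|^2\le2D_{\mathrm{KL}}(\nu'\,\|\,\nu)$ for the total variation norm; see \cite{PW}.

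\begin{lemma}\label{lem:entropy}
Let $\nu$ be a probability measure on $Z$ with $\mu_i*\nu=\nu$ for every $i$. Put $\eps_i=\max_{s\in S_i}\|s_*\nu-\nu\|$. Then $\sum_i\eps_i^2\le80d\kappa$.
\end{lemma}
\begin{proof}
Let $Y$ be $Z$, $M$ or a point, equipped with the image of $\nu$. Put $\Ent_i(Y)=\I(s;sz)$, where $s$ has law $\mu_i$ and $z$ is an independent random point of $Y$. Since $\Ent_i(Z)=\frac18\sum_{s\in S_i}D_{\mathrm{KL}}(s_*\nu\,\|\,\nu)$, Pinsker's inequality gives $\eps_i^2\le16\Ent_i(Z)$. It therefore suffices to prove that $\sum_i\Ent_i(Z)\le5d\kappa$.

Let $p\colon Y\to Y'$ be either the map from $M$ to a point or the projection $Z\to M$. Put $(D,\Lambda)=(d,e^\kappa)$ in the first case and $(D,\Lambda)=(2d-1,e^{2\kappa})$ in the second. The fibres of $p$ have dimension $D$, and the inverses of the elements of each $S_i$ are $\Lambda$-Lipschitz on them. We show that
\begin{equation}\label{eq:extension}
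\sum_i\Ent_i(Y)\le\sum_i\Ent_i(Y')+D\log\Lambda.
\end{equation}
Adding the two cases then proves the lemma.

Fix $r\ge1$. For each $i$, let $\omega_i=(s_{i,1},\dots,s_{i,r})$ have law $\mu_i^{\otimes r}$, with $z,\omega_0,\dots,\omega_{k-1}$ independent. Put $\omega=(\omega_i)_i$ and
\[
y=\Bigl(\prod_is_{i,1}\cdots s_{i,r}\Bigr)z.
\]
Read the $kr$ letters of this product from the left. Once the letters preceding a given letter $s$ are known, $y$ carries the same information as $sz'$, where $z'$ is obtained by applying the remaining letters to $z$. The point $z'$ is independent of $s$ and of the preceding letters, and it has the same law as $z$ by stationarity. The same holds after projecting to $Y'$, so the chain rule gives
\[
\I(\omega;p(y))=r\sum_i\Ent_i(Y').
\]
Put $\eps=\Lambda^{-r}/r$. Choose a Borel map $Y\to Y$ that preserves each fibre of $p$, moves points by at most $\eps$ in their fibre, and takes at most $C\eps^{-D}$ values on each fibre. Let $\hat y$ be the image of $y$. Since the $\omega_i$ are independent,
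\begin{equation}\label{eq:info-upper}
\sum_i\I(\omega_i;\hat y)\le\I(\omega;\hat y)\le r\sum_i\Ent_i(Y')+\log(C\eps^{-D}).
\end{equation}

For a lower bound, put $w_{i,j}=(s_{i,1}\cdots s_{i,j-1})^{-1}$. By the chain rule, independence of the letters, and data processing,
\[
\I(\omega_i;\hat y)=\sum_{j=1}^r\I\bigl(s_{i,j};(\hat y,s_{i,1},\dots,s_{i,j-1})\bigr)\ge\sum_{j=1}^r\I(s_{i,j};w_{i,j}\hat y).
\]
The $k$ walks commute, so the pair $(s_{i,j},w_{i,j}y)$ has the law of $(s,sz)$ with $s$ distributed by $\mu_i$. Moreover, $w_{i,j}\hat y$ is within $\Lambda^r\eps=1/r$ of $w_{i,j}y$. By lower semicontinuity, $\I(s_{i,j};w_{i,j}\hat y)\ge\Ent_i(Y)-o(1)$ as $r\to\infty$, uniformly in $j$. Substituting into \eqref{eq:info-upper}, dividing by $r$ and letting $r\to\infty$, we obtain \eqref{eq:extension}.
\end{proof}

\subsection{Slow growth and recurrence}

\begin{lemma}\label{lem:slow}
For every $\eta>0$ there are $k$ and $R\ge1$ such that $\E\log(2\|h_R\|_x)\le\eta R$ for all $x\in M$.
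\end{lemma}
\begin{proof}
Put $\varphi(z)=\int c(s,z)\,d\mu(s)$. Let $\nu$ be an extreme point of the set of $\mu$-stationary probability measures on $Z$. Since $\mu_i$ commutes with $\mu$, each $\mu_i*\nu$ is $\mu$-stationary. The average of these measures is $\nu$, so they all equal $\nu$, and Lemma~\ref{lem:entropy} applies.

Let $\chi(g)=\int c(g,z)\,d\nu(z)$. If $g$ is a word of length $n$ in $S_i^{\pm1}$, then $\|g_*\nu-\nu\|\le n\eps_i$. The cocycle identity then gives
\[
|\chi(sg)-\chi(s)-\chi(g)|\le n\kappa\eps_i\qquad(s\in S_i^{\pm1}).
\]
In particular, $|\chi(s)+\chi(s^{-1})|\le\kappa\eps_i$. Apply these bounds along the word of Lemma~\ref{lem:S}(2), with $S_i$ in place of $S$. We obtain $\bigl|\sum_{s\in S_i}\chi(s)\bigr|\le C\kappa\eps_i$, where $C$ depends only on that word. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:entropy},
\[
\Bigl|\int\varphi\,d\nu\Bigr|\le\frac{C\kappa}{k}\sum_i\eps_i\le C\kappa\sqrt{\frac{80d\kappa}{k}}.
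\]
By the Krein--Milman theorem, this bound holds for all $\mu$-stationary probability measures. By \eqref{eq:kappa}, we can fix $k$ so that its right-hand side is less than $\eta':=\eta/(4d)$.

We have $\E\,c(h_n,z)=n\int\varphi\,d\nu_{n,z}$, where $\nu_{n,z}=\frac1n\sum_{0\le j<n}\mu^{*j}*\delta_z$. Every weak limit of such measures with $n\to\infty$ is $\mu$-stationary, and $\varphi$ is continuous. Hence there is $n$ such that $|\E\,c(h_n,z)|\le\eta'n$ for all $z\in Z$.

Let $R=nq$, and split $h_R$ into $q$ independent blocks of length $n$. Then $c(h_R,z)$ is a sum of $q$ increments bounded by $\kappa n$, whose conditional expectations are bounded by $\eta'n$. Martingale differences are orthogonal, so
\[
\E|c(h_R,z)|\le\eta'R+2\kappa n\sqrt q.
\]
If $z_1,\dots,z_{2d}$ is an orthonormal basis of the fibre over $x$, then $\log(2\|h_R\|_x)\le\log(4d)+\sum_a|c(h_R,z_a)|$. The expectation of the right-hand side is at most $\eta R/2+O(\sqrt q)$, uniformly in $x$. It remains to take $q$ large.
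\end{proof}

From now on, fix $\eta>0$ with $220\eta<(\log8)/(10d)$, and let $k$ and $R$ be given by Lemma~\ref{lem:slow}.

\begin{lemma}\label{lem:recurrence}
Let $x_1,\dots,x_{10}\in M$. There are arbitrarily large $B$ for which some displacing element $\gamma$ satisfies, for every $1\le a\le10$,
\[
\dist(\gamma^{\pm1}y,x_a)\le B^2\dist(y,x_a)+B^{-10}\qquad\text{whenever }\dist(y,x_a)\le B^{-3}.
\]
\end{lemma}
\begin{proof}
The element $h_R$ takes finitely many values, and their derivatives are uniformly continuous. So there is $\eps>0$ such that, for each value $g$ and each $x\in M$, the maps $g$ and $g^{-1}$ are $2\|g\|_x$-Lipschitz on the $\eps$-balls about $x$ and $gx$, respectively. Let $r=nR$, write $h_r=g_n\cdots g_1$ as a product of independent copies of $h_R$, and put
\[
\Lambda(x)=\prod_{j=1}^n2\|g_j\|_{g_{j-1}\cdots g_1x},\qquad B=e^{20\eta r}.
\]
By Lemma~\ref{lem:slow}, $\E\sum_a\log\Lambda(x_a)\le10\eta r$. By Markov's inequality, with probability at least $1/2$ we have $\Lambda(x_a)\le B$ for all $a$. In that event, $h_r$ and $h_r^{-1}$ are $B$-Lipschitz on the $(\eps/B)$-balls about $x_a$ and $h_rx_a$, respectively.

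By \eqref{eq:spread}, at least $8^r/2$ distinct values of $h_r$ have this Lipschitz property. The pigeonhole principle in $M^{10}$ gives two of them, $h\ne h'$, such that
\[
\dist(hx_a,h'x_a)\le C8^{-r/(10d)}\le B^{-11}\qquad(1\le a\le10).
\]
The last inequality holds for large $r$, by the choice of $\eta$. The element $\gamma=h'^{-1}h$ is displacing. If $\dist(y,x_a)\le B^{-3}$ and $r$ is large, then $\dist(hy,h'x_a)\le B\dist(y,x_a)+B^{-11}<\eps/B$. Applying $h'^{-1}$ gives the estimate for $\gamma$. Exchanging $h$ and $h'$ gives it for $\gamma^{-1}$.
\end{proof}

\subsection{From recurrence to fixed points}
Let $P_i\le L\wr_XF$ be generated by the groups $L_q$ with $q\in U_i$ and by the elements of $F$ supported in $U_i$. These subgroups generate their direct product $P=P_0\times\dots\times P_{k-1}$. For $A\subset\{0,\dots,k-1\}$, let $\pi_A\colon P\to P$ be the projection onto $\prod_{i\in A}P_i$. The next lemma uses the double commutator trick of Higman~\cite{Hig54}.

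\begin{lemma}\label{lem:fixed}
Let $x\in M$, and let each of $c_1,c_2,c_3$ be a commutator of two elements of $P$. Then there is a nonempty set $A$ such that $\pi_A(c_1)$, $\pi_A(c_2)$ and $\pi_A(c_3)$ all fix $x$.
\end{lemma}
\begin{proof}
Write $c_j=[u_j,v_j]$. Apply Lemma~\ref{lem:recurrence} to the point $x$ and the nine points $u_j^{-1}x$, $v_j^{-1}x$, $u_j^{-1}v_j^{-1}x$. Along a sequence of values $B\to\infty$, we may assume that $A=A(\gamma)$ is constant.

Let $(u,v)=(u_j,v_j)$. Since $\gamma$ commutes with $P_i$ for $i\notin A$, we have $[u,\gamma]=\pi_A(u)\cdot\gamma\pi_A(u)^{-1}\gamma^{-1}$. The second factor commutes with $P$, because for $i\in A$ the interval $\gamma(U_i)$ is disjoint from $U_0,\dots,U_{k-1}$. Consequently,
\[
\pi_A(c_j)=[[u,\gamma],v]=(u\gamma u^{-1})\cdot\gamma^{-1}\cdot(v\gamma v^{-1})\cdot(vu\,\gamma^{-1}u^{-1}v^{-1}).
\]
The conjugating elements are bi-Lipschitz and do not depend on $B$. Apply the four factors to $x$ in turn. By Lemma~\ref{lem:recurrence}, the resulting points lie within $CB^{-10}$, $CB^{-8}$, $CB^{-6}$ and $CB^{-4}$ of $x$. The left-hand side does not depend on $B$, so it fixes $x$.
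\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
For each $0\le i<k$, choose a nontrivial commutator $t_i$ of two elements of $F$ supported in $U_i$, and a point $q_i\in X\cap U_i$ moved by $t_i$. The points $t_i^n(q_i)$, for $n\in\Z$, are distinct.

We show that $m=k-1$ works. Otherwise, some $x\in M$ is moved by $[L_q,L_q]$ for $k$ distinct values of $q$. Since $F$ is transitive on increasing $k$-tuples, after replacing $x$ by a point of its $F$-orbit we may assume that these values are $q_0,\dots,q_{k-1}$. Choose $u_i,v_i\in L_{q_i}$ with $[u_i,v_i]x\ne x$. Define elements of $P$ by
\[
t=\prod_jt_j,\qquad u=\prod_jt^ju_jt^{-j},\qquad v=\prod_jv_j,
\]
and put $c_1=t$, $c_2=[u,t^k]$ and $c_3=[v,t^{-k}]$. Each of these three elements is a commutator in $P$.

Fix $0\le i<k$. Both $c_1^{-i}c_2c_1^i$ and $c_3$ lie in $\bigoplus_qL_q$. In the factor $P_j$, the first has the entry $u_j$ at $t^{j-i}(q_j)$ and the entry $u_j^{-1}$ at $t^{k+j-i}(q_j)$. The second has the entry $v_j$ at $q_j$ and the entry $v_j^{-1}$ at $t^{-k}(q_j)$. All other entries are trivial. As $|j-i|<k$, the only position they share is $q_i$. Hence
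\[
[c_1^{-i}c_2c_1^i,\,c_3]=[u_i,v_i].
\]
Let $A$ be given by Lemma~\ref{lem:fixed}, and take $i\in A$. Applying $\pi_A$ to the last identity expresses $[u_i,v_i]$ as a word in $\pi_A(c_1),\pi_A(c_2),\pi_A(c_3)$. So $[u_i,v_i]$ fixes $x$, a contradiction.
\end{proof}

\end{document}
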